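\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Positive current for driven exclusion with quenched bond disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the asymmetric exclusion process in dimension $d\ge2$ when the bonds parallel to the field carry independent random rates, which may vanish, and the other bonds carry symmetric exchanges. We prove that the stationary current is bounded away from zero uniformly in the volume. This holds at every density, for every field strength, and for any dilution short of removing all the driven bonds. It remains true when a small fraction of the bonds push against the field. The proof turns the integrated current into an interface obeying a comparison principle, and shows that this interface has positive speed under a finite size criterion. The criterion is then derived from a local form of entropy production.
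\end{abstract}

\maketitle

\section{Introduction}

Hard-core particles driven through a frozen random network are a basic model for transport in porous materials and disordered conductors. The first thing to decide about such a system is whether it conducts, that is, whether the stationary current per bond stays positive as the sample grows.

Physicists have studied this question since the 1980s. Barma and Dhar \cite{BD} predicted that a single particle on a percolation cluster has zero speed in a strong field, which was proved in \cite{BGP,Sz}. Ramaswamy and Barma \cite{RB} argued that exclusion restores the current of a random network, because the traps fill up. Exclusion also creates a mechanism that works in the opposite direction. Tripathy and Barma \cite{TB} found that in dimension one, rare stretches of bonds pointing against the field, called backbends, make the system separate into an almost full and an almost empty region. The current then tends to zero with the size of the sample. We refer to \cite{Barma,Krug} for reviews.

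The mathematical results are essentially one-dimensional. Hydrodynamic limits in a random environment were obtained in \cite{Sep,BGRS}, and the flux for dilute site disorder was estimated in \cite{BB}. On a random comb the current can be computed, since there is a stationary product measure \cite{DM}. In dimension $d\ge2$ we know of no lower bound uniform in the volume, except when the stationary measure is explicit. This is so even if the rates take two positive values. In dimension one the current is monotone in the forward rates, which allows a comparison with a homogeneous system. No such monotonicity is available when particles can change lanes. One must therefore exclude directly that the particles gather into large full domains, separated by large empty ones, with the current confined to the walls between them.

We solve this problem when the disorder sits on the driven bonds. On the torus $(\Z/N\Z)^d$, a particle crosses the bond $\{x,x+e_1\}$ at rate $a_x$ along the field and at rate $b_x$ against it, subject to exclusion. It crosses every other bond at rate one. Let $j_N(\rho)$ be the stationary current per bond at density $\rho$, see \eqref{e:current}.

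\begin{theorem}\label{t:main}
Let $d\ge2$, $\Lambda\ge1$, $q\in[0,1)$ and $\rho\in(0,1)$. Let $(a_x)$ be i.i.d.\ with values in $[0,\Lambda]$ and $\PP(a_0>0)>0$, and put $b_x=qa_x$. There is $c>0$ such that
\begin{equation}\label{e:main}
\lim_{N\to\infty}\PP\big(j_N(\rho)\ge c\big)=1 .
\end{equation}
Moreover, there is $\varepsilon_0>0$ such that \eqref{e:main} still holds if each pair $(a_x,b_x)$ is replaced, independently and with probability $\varepsilon\le\varepsilon_0$, by a sample from an arbitrary fixed law on $[0,\Lambda]^2$.
\end{theorem}

The first statement covers the totally asymmetric process with random rates, and the lattice in which each driven bond is kept with any probability $p>0$. The second covers backbends. By a change of time, the rate of lane changes can be arbitrarily small. Thus each lane may be cut into finite pieces, and any positive coupling between the lanes makes the medium conduct. Since the current is at most $\Lambda$ times the density of bonds joining a particle to a hole, complete phase separation does not occur.

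We do not settle the case of the isotropic percolation cluster, which was the original setting of \cite{RB}. Our proof needs all the transverse bonds to be present with equal rates, so the medium has no dead ends. We return to this point in Section~\ref{s:conclusion}.

The proof has two parts. Lane changes act on the density by a linear heat equation. If the longitudinal current is integrated against the corresponding heat kernel, one obtains a height function whose slope gives the density, up to a linear fluctuation field. At a local minimum of the height in the direction of the field, the density is close to $\rho$ and does not increase downstream. Such a profile is out of equilibrium, so particles have to flow and the minimum is pushed up. We express this last step as a finite size criterion. Theorem~\ref{t:criterion} states that the criterion forces the height to grow linearly, in spite of the rare regions where the environment or the fluctuation field is atypical. The second part of the proof checks the criterion.

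Several tools are borrowed. Removing the solution of the linear equation to reach a pathwise problem is a standard device for stochastic PDEs, see \cite{DD}. Lemma~\ref{l:paths} is a directed variant of the estimates for greedy lattice animals in \cite{Martin}. Lemma~\ref{l:sites} adapts the multiscale scheme of Bodineau and Teixeira \cite{BT}, in which a good box contains a bounded number of separated defects and the losses are summable over the scales. In Section~\ref{s:application} we tilt the generator at the symmetric point of the fluctuation theorem \cite{LS}, and we use the Feynman--Kac and moving particle estimates of hydrodynamic limit theory \cite{KL}.

Section~\ref{s:model} states the criterion, Section~\ref{s:renorm} deduces the positivity of the current from it, and Section~\ref{s:application} verifies it.

\section{Model}\label{s:model}

Fix $d\ge2$ and $\Lambda\ge1$. We write the sites of $\T_N=(\Z/N\Z)^d$ as $x=(n,y)$, where $n$ is the coordinate along $e=e_1$. The sites with a given $n$ form a \emph{layer}. The bonds $\{x,x+e\}$ are \emph{longitudinal} and the others are \emph{transverse}. Balls $B(x,r)$ refer to the supremum norm, and functions on $\T_N$ are identified with periodic functions on $\Z^d$. We put $\nabla f(x)=f(x+e)-f(x)$.

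The environment $\omega=(a_x,b_x)_{x\in\T_N}$ is i.i.d.\ under $\PP$, with values in $[0,\Lambda]^2$ and $\PP(a_0>0)>0$. Its single-site law does not depend on $N$. Given $\omega$, the process $\eta_t\in\{0,1\}^{\T_N}$ has law $\bP$ and generator
\begin{equation}\label{e:generator}
\begin{split}
\cL f(\eta)={}&\sum_{\{w,w'\}\text{ transverse}}\big(f(\eta^{w,w'})-f(\eta)\big)\\
&+\sum_x\big[a_x\eta_x(1-\eta_{x+e})+b_x\eta_{x+e}(1-\eta_x)\big]\big(f(\eta^{x,x+e})-f(\eta)\big),
\end{split}
\end{equation}
where $\eta^{w,w'}$ is obtained by exchanging the values at $w$ and $w'$. A \emph{jump} always means an exchange that changes the configuration. Let $J_t(x)$ be the net number of particles that have crossed from $x$ to $x+e$ by time $t$. Let $\bar J_t(x)$ be the total number of jumps across this bond.

With probability tending to one, every layer contains a site with $a_x>0$. A particle can then be passed from any nonempty layer to the next one, unless the latter is full. Such a move is undone by performing the $N-1$ other moves around the ring in a suitable order. Hence the process with $\lfloor\rho N^d\rfloor$ particles is irreducible. Its stationary current is
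\begin{equation}\label{e:current}
j_N(\rho)=\lim_{t\to\infty}\frac1{tN^d}\sum_{x\in\T_N}\bE\big[J_t(x)\big],
\end{equation}
and it does not depend on the initial configuration.

The criterion involves a large integer $\ell$, which stays fixed as $N\to\infty$. Constants $c,C$ may change from line to line and never depend on $\ell$, $N$ or $\rho$. In Sections~\ref{s:model} and~\ref{s:renorm} they depend only on $d$ and $\Lambda$. Let $\psi$ be the probability measure on $\Z^d$ given by
\[
\psi(z)=c_\ell\prod_{i=1}^d\frac1{\cosh(z_i/\ell)},\qquad\text{and put}\qquad
\av f(x)=\sum_{z\in\Z^d}\psi(z)f(x+z).
\]
We will use that
\begin{equation}\label{e:psi}
\psi(z)\le C\ell^{-d}e^{-|z|_1/\ell},\qquad \psi(z')\le e^{|z-z'|_1/\ell}\,\psi(z).
\end{equation}
The first and second discrete derivatives of $\psi$ at $z$ are bounded by $C\psi(z)/\ell$ and $C\psi(z)/\ell^2$. Therefore the smoothed density $u_t=\av{\eta_t}$ has first derivatives bounded by $C/\ell$ and second derivatives bounded by $C/\ell^2$.

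We observe the current during the time $\tau=\ell^{3/2}$, with a small penalty for each jump:
\[
F=\av{J_\tau}-\ell^{-1/5}\av{\bar J_\tau}.
\]
Consider the inequality
\begin{equation}\label{e:local}
F(x)\ \ge\ \ell^{2/5}\,u_0(x)\big(1-u_0(x)\big)-\tau\big(\nabla u_0(x)\big)_+-\ell^{1/3}.
\end{equation}
It says that a mixture of particles and holes produces a current, unless the density increases downstream. This exception is needed, since a full region lying downstream of an empty one can be in equilibrium.

We call $x$ \emph{good} if \eqref{e:local} has $\bP$-probability at least $1-\ell^{-6}$, for every initial configuration and every environment that agrees with $\omega$ on $B(x,\ell^2)$. Otherwise $x$ is \emph{bad}. By definition, this depends only on the environment in $B(x,\ell^2)$.

\medskip\noindent\textbf{Finite size criterion at scale $\ell$.} For all large $N$,
\begin{equation}\label{e:criterion}
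\PP(\text{the origin is bad})\le\ell^{-16d}.
\end{equation}

\begin{theorem}\label{t:criterion}
There is $c_0=c_0(d,\Lambda)$ with the following property. Let $\rho\in(0,1)$, and suppose that \eqref{e:criterion} holds for one integer $\ell\ge c_0\,(\rho(1-\rho))^{-15}$. Then
\[
\lim_{N\to\infty}\PP\Big(j_N(\rho)\ge\frac1{2\tau}\Big)=1 .
\]
\end{theorem}

\section{Renormalization}\label{s:renorm}

In this section $\rho$ and $\ell$ are as in Theorem~\ref{t:criterion}, with $c_0$ large, and $N$ is large compared with $\ell$. We start from a configuration of $\lfloor\rho N^d\rfloor$ particles in which the numbers of particles in any two layers differ by at most one. We put $h=\lfloor\ell^{5/6}\rfloor$, and we write $\cF_k$ for the history of the process up to time $k\tau$.

\subsection{An effective interface}

Let $\Delta$ be the discrete Laplacian in the variable $y$. Let $P_t=e^{t\Delta}$, with kernel $p_t(y,y')$. Transverse exchanges are symmetric, so
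\[
d\eta_t(x)=\Delta\eta_t(x)\,dt+dM_t(x)+dJ_t(x-e)-dJ_t(x),
\]
where $M_t(x)$ is the martingale obtained by compensating the transverse jumps at $x$. Define the \emph{height} and the \emph{fluctuation field} by
\[
H_t=\int_0^tP_{t-s}\av{dJ_s},\qquad
Z_t=P_t\av{\eta_0}-\rho+\int_0^tP_{t-s}\av{dM_s}.
\]
Duhamel's formula gives
\begin{equation}\label{e:slope}
u_t(x)=\rho+Z_t(x)+H_t(x-e)-H_t(x).
\end{equation}
Since $P_t$ and $\av\cdot$ preserve sums over the torus,
\begin{equation}\label{e:sum}
\sum_xH_t(x)=\sum_xJ_t(x).
\end{equation}
It is therefore enough to show that $H$ grows linearly.

Let $F_k$ be the quantity $F$ computed on the time interval $[k\tau,(k+1)\tau]$, and let $A_k=\av{\bar J_{(k+1)\tau}-\bar J_{k\tau}}$. We call $(x,k)$ \emph{regular} if the following two conditions hold:
\begin{itemize}
\item the inequality \eqref{e:local} holds with $F_k$ and $u_{k\tau}$ in place of $F$ and $u_0$;
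\item $|Z_{k\tau}(x+ie)|\le\ell^{-1/3}$ for all $|i|\le h$.
\end{itemize}
The \emph{loss} at $(x,k)$ is
\[
\xi_k(x)=\big(1+2A_k(x)\big)\,\one\{(x,k)\text{ is not regular}\}.
\]

\begin{lemma}\label{l:step}
For all $k\ge0$ and all $(n,y)$,
\begin{equation}\label{e:step}
H_{(k+1)\tau}(n,y)\ge\sum_{y'}p_\tau(y,y')\Big[\min_{|i|\le h}H_{k\tau}(n+i,y')+1-\xi_k(n,y')\Big].
\end{equation}
\end{lemma}

\begin{proof}
We have $P_r\av f(x)=\sum_z\psi_r(z)f(x+z)$, where $\psi_r(z)$ is the expectation of $\psi(z-Y_r)$ and $Y$ is the transverse random walk on $\Z^{d-1}$. For $r\le\tau$, \eqref{e:psi} gives $|\psi_r/\psi-1|\le C\sqrt\tau/\ell=C\ell^{-1/4}$. Hence $|\psi_r-\psi_\tau|\le\ell^{-1/5}\psi_\tau$, and
\[
H_{(k+1)\tau}=P_\tau H_{k\tau}+\int_{k\tau}^{(k+1)\tau}P_{(k+1)\tau-s}\av{dJ_s}\ \ge\ P_\tau\big[H_{k\tau}+F_k\big].
\]
Fix $x$, drop the time $k\tau$ from the notation, and put $D=H(x)-\min_{|i|\le h}H(x+ie)\ge0$. It remains to prove that
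\begin{equation}\label{e:DF}
D+F_k(x)\ge1-\xi_k(x).
\end{equation}
If $(x,k)$ is not regular, this follows from $F_k\ge-2A_k$.

Suppose that $(x,k)$ is regular. We sum \eqref{e:slope} over $h$ consecutive sites and use the expansion $u(x+ie)=u(x)+i\nabla u(x)+O(i^2/\ell^2)$. This yields
\[
H(x)-H(x\pm he)=\pm h\big(u(x)-\rho\big)+\frac{h^2}2\nabla u(x)+O\big(h/\ell+h^3/\ell^2+h\ell^{-1/3}\big).
\]
The error is $O(\sqrt\ell)$, so
\begin{equation}\label{e:drop}
D\ge h|u(x)-\rho|+\frac{h^2}2\nabla u(x)-C\sqrt\ell .
\end{equation}
By \eqref{e:local} and $|\nabla u|\le C/\ell$, we have $F_k(x)\ge-C_1\sqrt\ell$ for some constant $C_1$. Thus \eqref{e:DF} holds if $D\ge C_1\sqrt\ell+1$. Otherwise \eqref{e:drop} gives
\[
\tau\nabla u(x)\le C\tau\sqrt\ell/h^2\le C\ell^{1/3},\qquad
|u(x)-\rho|\le C\big(\sqrt\ell/h+h/\ell\big)\le C\ell^{-1/6}.
\]
Then \eqref{e:local} implies $F_k(x)\ge\ell^{2/5}\rho(1-\rho)-C\ell^{1/3}$. This is at least $1$, because $\ell^{1/15}\rho(1-\rho)\ge c_0^{1/15}$ and $c_0$ is large.
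\end{proof}

We now iterate \eqref{e:step} backwards in time. Fix $x=(n,y)$, an integer $K$ and a realization of the exclusion process. Let $Y_K=y,Y_{K-1},\dots,Y_0$ be an independent random walk with kernel $p_\tau$, and write $\mathsf E$ for its expectation. Put $n_K=n_{K-1}=n$. For $1\le k\le K-1$, let $n_{k-1}$ be the smallest minimizer of $H_{k\tau}(\cdot,Y_k)$ among the integers within distance $h$ of $n_k$. With $X_k=(n_k,Y_k)$, Lemma~\ref{l:step} and $H_0=0$ give
\begin{equation}\label{e:control}
H_{K\tau}(x)\ \ge\ K-\mathsf E\sum_{k=0}^{K-1}\xi_k(X_k).
\end{equation}
The longitudinal coordinate of this path is free to look for defects, but its transverse coordinate is a random walk. We have to show that the path meets few defects.

\subsection{Dynamical defects}

Events that are rare given the past are handled by counting coarse-grained paths.

\begin{lemma}\label{l:paths}
Let $s\ge1$ be an integer. Let $E_k(n')\in\cF_{k+1}$, for $k\ge0$ and $n'\in\Z$, be events such that $\bP(E_k(n')\mid\cF_{(k+1-s)_+})\le\varepsilon$. Then for all $K$ and $n$,
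\[
\bE\,\max\sum_{k=0}^{K-1}\one_{E_k(n_k)}\le CK\sqrt{sh\varepsilon},
\]
where the maximum is over the integer sequences with $n_K=n$ and $|n_{k+1}-n_k|\le h$.
\end{lemma}

\begin{proof}
By splitting the indices into residue classes modulo $s$, we reduce to the case $s=1$, with $sh$ in place of $h$. We may assume that $0<h\varepsilon\le1$. Let $m=\lceil(h\varepsilon)^{-1/2}\rceil$.

If $K\le m$, each $n_k$ takes at most $3mh$ values. The expectation is then at most $3Kmh\varepsilon\le6K\sqrt{h\varepsilon}$.

If $K>m$, associate with each sequence the list of the numbers $\lfloor n_{K-im}/(mh)\rfloor$, $0\le i\le K/m$. There are at most $3^{K/m}$ lists. Given the list, $n_k$ belongs to a deterministic set of $3mh$ integers. Let $I_k$ be the indicator that $E_k(n')$ occurs for some $n'$ in this set. Then $\bE[e^{I_k}\mid\cF_k]\le1+6mh\varepsilon$, so $\bE\exp(\sum_kI_k)\le\exp(6Kmh\varepsilon)$. We sum over the lists and apply Jensen's inequality. The expectation in the statement is at most $K(m^{-1}\log3+6mh\varepsilon)\le CK\sqrt{h\varepsilon}$.
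\end{proof}

The field $Z$ has a long memory, so we decompose it according to the age of the noise. Let $T_0=0$ and $T_j=2^j\ell^2$ for $j\ge1$. For $j\ge0$, put
\[
Z^j_t=\int_{(t-T_{j+1})_+}^{(t-T_j)_+}P_{t-s}\av{dM_s},\qquad
\delta_j=\frac1{30}\,\ell^{-1/3}\,2^{-j/8}.
\]
Note that $\sum_j\delta_j\le\ell^{-1/3}/2$. As $t\to\infty$, $P_t\av{\eta_0}$ converges to an average of the densities of the layers, and these lie within $2N^{1-d}$ of $\rho$. Hence there is $k_0=k_0(N)$ such that, for $k\ge k_0$,
\begin{equation}\label{e:Zsmall}
|Z^j_{k\tau}(x)|\le\delta_j\ \text{ for all }j\ge0\quad\Longrightarrow\quad|Z_{k\tau}(x)|\le\ell^{-1/3}.
\end{equation}

\begin{lemma}\label{l:Z}
Conditionally on the history up to time $(t-T_{j+1})_+$, the probability that $|Z^j_t(x)|>\delta_j$ is at most $2\exp(-c\,\ell^{1/3}2^{j/4})$.
\end{lemma}

\begin{proof}
Write $P_r\av f(x)=\sum_{w\in\T_N}g_r(w)f(w)$. Then $g_r=P_rg_0$ is a probability vector. Let $\bar g$ be its average in each layer, which does not depend on $r$. We have $g_r\le C\ell^{-d}$ by \eqref{e:psi}. For $r\ge1$ we also have the standard bound $|p_r(y,y')-N^{1-d}|\le Cr^{-1/2}$. Therefore
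\[
\|g_r-\bar g\|_\infty\le\sigma:=C\,2^{-j/2}\ell^{-1}\qquad\text{for all }r\ge T_j .
\]
The variable $Z^j_t(x)$ is the final value of a martingale. Its jumps have size $|g_r(w)-g_r(w')|\le2\sigma$, where $\{w,w'\}$ is a transverse bond and $r\ge T_j$. Its predictable quadratic variation is at most
\[
\int_{T_j}^\infty\sum_{\{w,w'\}\text{ transverse}}\big(g_r(w)-g_r(w')\big)^2dr=\frac12\|g_{T_j}-\bar g\|_2^2\le\sigma .
\]
A martingale started at zero, with jumps at most $\alpha$ in absolute value and predictable variation at most $v$, exceeds $\delta$ in absolute value with probability at most $2\exp(-\delta^2/(2v+2\alpha\delta))$, see \cite{vdG}. Here this is at most $2\exp(-c\delta_j^2/\sigma)$.
\end{proof}

\subsection{Defects of the environment}

The path may return many times to the same bad site, so Lemma~\ref{l:paths} does not apply to these. We use instead that the transverse walk cannot be held near a small set. Let $\mathcal B_0$ be the set of bad sites, and let
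\[
L_0=\ell^2,\qquad L_{j+1}=L_j^4 .
\]
We put $x$ in $\mathcal B_{j+1}$ if $B(x,L_{j+1})$ contains nine points of $\mathcal B_j$ at mutual distances greater than $4L_j$. Let $j_*$ be the first index with $L_{j_*+1}>N$.

\begin{lemma}\label{l:sites}
We have $\PP(\mathcal B_{j_*}\neq\emptyset)\le N^{-d}$. If $\mathcal B_{j_*}=\emptyset$, then for every realization of the exclusion process the path in \eqref{e:control} satisfies
\[
\mathsf E\sum_{k=0}^{K-1}\one\{X_k\in\mathcal B_0\}\le CK\ell^{-2}+C_N,
\]
where $C_N$ depends neither on $K$ nor on the realization.
\end{lemma}

\begin{proof}
By induction, the event $\{x\in\mathcal B_j\}$ depends only on the environment in $B(x,2L_j)$. Let $\pi_j$ be its probability. Independence gives
\[
\pi_{j+1}\le(3L_{j+1})^{9d}\,\pi_j^9 .
\]
The criterion \eqref{e:criterion} says that $\pi_0\le L_0^{-8d}$. If $\pi_j\le L_j^{-8d}$, then $\pi_{j+1}\le3^{9d}L_j^{-36d}\le L_{j+1}^{-8d}$. Since $L_{j_*}>N^{1/4}$, we get $\pi_{j_*}\le N^{-2d}$, and the first claim follows by a union bound.

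Assume now that $\mathcal B_{j_*}=\emptyset$. Then $\mathcal B_0$ is contained in the union of the sets $S_j=\mathcal B_j\setminus\mathcal B_{j+1}$, $j<j_*$. Fix such a $j$. We first observe that
\begin{equation}\label{e:cover}
\text{in any ball $Q$ of radius $L_{j+1}/2$, the set $S_j$ is covered by eight balls of radius $4L_j$.}
\end{equation}
Indeed, if $x\in Q\cap S_j$, then $Q\subset B(x,L_{j+1})$. As $x\notin\mathcal B_{j+1}$, a maximal subset of $\mathcal B_j\cap B(x,L_{j+1})$ with mutual distances greater than $4L_j$ has at most eight points.

Follow the path in the order $X_{K-1},X_{K-2},\dots$, and cut it into windows of $m=\lfloor L_{j+1}/(2\ell)\rfloor$ steps. Condition on the path up to the first point of a window, and let $Q$ be the ball of radius $L_{j+1}/2$ around this point. During the window, the longitudinal coordinate moves by at most $mh\le L_{j+1}/2$. By Doob's inequality, the path therefore leaves $Q$ with probability at most $Cm\tau/L_{j+1}^2\le C/L_j$.

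While the path is in $Q$, \eqref{e:cover} shows that it can visit $S_j$ only when the first coordinate of $Y$ lies in a fixed set of at most $CL_j$ values. The increments of $Y$ are independent of the conditioning, and $m\tau\le N^2$. So at the $i$-th step of the window this has probability at most $CL_j/\sqrt{i\tau}$. The expected proportion of the window spent in $S_j$ is thus at most
\[
\frac1m+\frac C{L_j}+\frac{CL_j}{\sqrt{m\tau}}\le\frac C{L_j},
\]
where we used $m\tau\ge L_{j+1}=L_j^4$. We conclude by summing over the windows and over $j$, since $\sum_j1/L_j\le2\ell^{-2}$. The incomplete windows account for $C_N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:criterion}]
Fix an environment for which the process is irreducible and $\mathcal B_{j_*}=\emptyset$. These conditions hold with probability tending to one. For $i,j\ge0$, consider the events
\begin{align*}
E_k(x)&=\{x\text{ is good, and \eqref{e:local} fails at $x$ for }F_k\text{ and }u_{k\tau}\},\\
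E_k^j(x)&=\{|Z^j_{k\tau}(x+re)|>\delta_j\text{ for some }|r|\le h\},\\
\tilde E_k^i(x)&=\{A_k(x)>2\Lambda\tau+i\}.
\end{align*}
By \eqref{e:Zsmall} and the definition of the loss,
\[
\xi_k(x)\le(1+4\Lambda\tau)\Big(\one_{k<k_0}+\one_{x\in\mathcal B_0}+\one_{E_k(x)}+\sum_j\one_{E^j_k(x)}\Big)+2\sum_i\one_{\tilde E^i_k(x)} .
\]
We apply Lemma~\ref{l:paths} to each family of events, for a fixed realization of the walk $Y$.

For $E_k$, the Markov property allows us to take $s=1$ and $\varepsilon=\ell^{-6}$.

For $E^j_k$, Lemma~\ref{l:Z} allows us to take $s=1+\lceil T_{j+1}/\tau\rceil\le C2^j\sqrt\ell$ and $\varepsilon=6h\exp(-c\,\ell^{1/3}2^{j/4})$.

Finally, given $\cF_k$, the variable $A_k(x)$ is dominated by a convex combination of Poisson variables of mean $\Lambda\tau$. Hence $\bE[e^{A_k(x)}\mid\cF_k]\le\exp(7\Lambda\tau/4)$. For $\tilde E^i_k$ we can thus take $s=1$ and $\varepsilon=\exp(-\tau/4-i)$.

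The sum of all the corresponding quantities $\sqrt{sh\varepsilon}$ is at most $C\ell^{-2}$. Together with Lemma~\ref{l:sites}, this gives
\[
\limsup_{K\to\infty}\frac1K\,\bE\,\mathsf E\sum_{k=0}^{K-1}\xi_k(X_k)\le C\tau\ell^{-2}=C\ell^{-1/2}\le\frac12 .
\]
By \eqref{e:control}, $\liminf_K\bE[H_{K\tau}(x)]/K\ge1/2$ for every $x$. In view of \eqref{e:sum} and \eqref{e:current}, this means that $j_N(\rho)\ge1/(2\tau)$.
\end{proof}

\begin{remark}
Apart from irreducibility and the criterion, this section used only that the longitudinal jump rates are bounded. In particular, attractiveness played no role.
\end{remark}

\section{Application of the criterion}\label{s:application}

\subsection{Random conductances in a uniform field}

Fix $q\in[0,1)$ and $\alpha\in(0,1]$. In this subsection the constants may also depend on $q$ and $\alpha$. Put $R=\lceil(\log\ell)^2\rceil$.

\begin{proposition}\label{p:good}
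If $\ell$ is large enough and $N>10\ell^2$, then the origin is good whenever
\begin{align}
&b_w=qa_w\text{ for every }w\in B(0,\ell^2),\label{e:h1}\\
&\text{for every }w\in B(0,\ell^2/2)\text{ there is }0\le i\le R\text{ with }a_{w+ie_2}\ge\alpha.\label{e:h2}
\end{align}
\end{proposition}

Both conditions depend only on the environment in $B(0,\ell^2)$. So we fix any environment that satisfies them and any initial configuration, and we estimate the probability of \eqref{e:local} at the origin.

Define the local functions
\[
\chi_w=\sum_{i=1}^d|\eta_{w+e_i}-\eta_w|,\qquad
G_w=\nabla\eta(w)+\sum_{i=2}^d\big(\nabla\eta(w)+\nabla\eta(w+e_i)\big).
\]
The first counts the bonds at $w$ that join a particle to a hole. The second is a sum of $2d-1$ longitudinal gradients. Let $S\subset B(0,\ell^{3/2})$, and let $V$ be the set of sites within distance $R+1$ of $S$. Put
\[
\theta=\tfrac12\log(1/q)\quad\text{if }q>0,\qquad\theta=\log\ell\quad\text{if }q=0 .
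\]
Let $\cL^\theta$ be the operator on functions of $\{0,1\}^V$ obtained from \eqref{e:generator} as follows. We keep only the bonds contained in $V$, and we multiply the term $f(\eta^{x,x+e})$ by $e^{-\theta}$ for a forward jump and by $e^{\theta}$ for a backward jump. Norms and scalar products $(\cdot,\cdot)$ are taken with respect to the counting measure on $\{0,1\}^V$.

\begin{lemma}\label{l:static}
Let $\Gamma=(3+q)/(1-q)$. There is $c>0$ such that, with $\gamma=cR^{-d-1}$ and $\Phi=\gamma\sum_{w\in S}(\chi_w-\Gamma G_w)$, every $f\ge0$ of norm one satisfies
\[
\big(f,(\cL^\theta+\Phi)f\big)\le\Lambda\ell^{-2}|V| .
\]
\end{lemma}

\begin{proof}
Let $\mu$ be the probability measure with weights $f^2$. For distinct $s,s'\in V$, put
\[
f[s,s']=\mu(\eta_s=1,\ \eta_{s'}=0)^{1/2}.
\]
We attach a nonnegative energy to each bond of $V$:
\begin{align*}
\cE_{w,w'}&=\frac12\sum_\eta\big(f(\eta^{w,w'})-f(\eta)\big)^2&&\text{if $\{w,w'\}$ is transverse},\\
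\cE_{w,w+e}&=\frac{a_w}2\big(f[w,w+e]-\sqrt q\,f[w+e,w]\big)^2 .
\end{align*}
A transverse bond contributes exactly its energy to $-(f,\cL^\theta f)$. With $\eta'=\eta^{w,w+e}$, the longitudinal bond at $w$ contributes
\[
a_w\sum_{\eta:\ \eta_w=1,\ \eta_{w+e}=0}\Big(f(\eta)^2+qf(\eta')^2-(e^{-\theta}+qe^\theta)f(\eta)f(\eta')\Big).
\]
If $q>0$, the summand equals $(f(\eta)-\sqrt qf(\eta'))^2$, so the contribution is at least $\cE_{w,w+e}$ by the triangle inequality. If $q=0$, the summand is at least $\frac12f(\eta)^2-\frac12\ell^{-2}f(\eta')^2$. In both cases, if $\cE$ is the sum of all the energies,
\begin{equation}\label{e:form}
(f,\cL^\theta f)\le-\cE+\Lambda\ell^{-2}|V| .
\end{equation}

Fix $w\in S$, and let $\cE(w)$ be the total energy of the bonds in $B(w,R+1)$. Let $s$ be $w$ or one of its transverse neighbours, and let $s'$ be $w+e$ or one of its transverse neighbours. If one of these two sites is moved across a transverse bond, then $f[s,s']$ and $f[s',s]$ change by at most the square root of twice the energy of that bond. This is the triangle inequality, since the other site lies in a different layer and is not affected by the exchange.

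By \eqref{e:h2}, at most $2R+2$ such moves bring $(s,s')$ to a pair $(v,v+e)$ with $a_v\ge\alpha$. The moves stay in $B(w,R+1)$ and use each bond at most twice. The Cauchy--Schwarz inequality then gives
\[
f[s,s']\le\sqrt q\,f[s',s]+C\sqrt{R\,\cE(w)},\qquad\text{hence}\qquad
f[s,s']^2\le\frac{1+q}2f[s',s]^2+CR\,\cE(w).
\]
Now $f[s',s]^2-f[s,s']^2=\mu(\eta_{s'}-\eta_s)$ and $f[s',s]^2+f[s,s']^2=\mu(|\eta_{s'}-\eta_s|)$. So the last inequality can be rewritten as
\begin{equation}\label{e:pair}
\mu(|\eta_{s'}-\eta_s|)\le\Gamma\,\mu(\eta_{s'}-\eta_s)+CR\,\cE(w).
\end{equation}
For $i\ge2$, the quantity $|\eta_{w+e_i}-\eta_w|$ is at most half the sum of $|\eta_{s'}-\eta_s|$ over $s\in\{w,w+e_i\}$ and $s'\in\{w+e,w+e_i+e\}$. Half the corresponding sum of $\eta_{s'}-\eta_s$ equals $\nabla\eta(w)+\nabla\eta(w+e_i)$. Thus \eqref{e:pair} yields $\mu(\chi_w-\Gamma G_w)\le CR\,\cE(w)$.

Each bond appears in at most $CR^d$ of the sums $\cE(w)$. Hence $\mu(\Phi)\le\cE$ if $c$ is small, and we conclude by \eqref{e:form}.
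\end{proof}

We next turn this into an estimate on trajectories. Let $J^V_t$ be the sum of the currents $J_t(w)$ over the longitudinal bonds contained in $V$. Let $N^V_t$ be the number of jumps up to time $t$ across the bonds with exactly one endpoint in $V$. The influence of the rest of the torus is controlled by charging $\beta=2\log\ell$ for each of these jumps.

\begin{lemma}\label{l:FK}
With probability at least $1-e^{-R}$,
\begin{equation}\label{e:FK}
\theta J^V_\tau+\beta N^V_\tau\ \ge\ \int_0^\tau\Phi(\eta_t)\,dt-|V|-R .
\end{equation}
\end{lemma}

\begin{proof}
Let $\sigma_w$ be the operator that flips the occupation of $w$, and put
\[
\cM=\cL^\theta+\Phi+2d\Lambda\ell^{-2}\sum_{w\in V}\sigma_w,\qquad g_t=e^{(\tau-t)\cM}1 .
\]
The off-diagonal entries of $\cM$ are nonnegative, so $g_t>0$. We claim that
\[
\exp\Big(-\theta J^V_t-\beta N^V_t+\int_0^t\Phi(\eta_s)\,ds\Big)\,g_t(\eta_t|_V),\qquad0\le t\le\tau,
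\]
is a supermartingale. After division by the exponential factor, its drift equals $\partial_tg_t+(\cL^\theta+\Phi)g_t$ plus one term for each bond leaving $V$. For a bond with endpoint $w\in V$, this term is $r\,(\ell^{-2}\sigma_wg_t-g_t)$, where $r\in[0,\Lambda]$ is its current jump rate. There are at most $2d$ such bonds for each $w$. So the drift is at most $\partial_tg_t+\cM g_t=0$, which proves the claim.

The supremum of $(f,\cM f)$ over unit vectors is attained at a nonnegative $f$. By Lemma~\ref{l:static} it is at most $(2d+1)\Lambda\ell^{-2}|V|$. Therefore, for large $\ell$,
\[
\max g_0\le\|e^{\tau\cM}\|\,\|1\|\le\exp\big((2d+1)\Lambda\ell^{-1/2}|V|\big)\,2^{|V|/2}\le e^{|V|}.
\]
Since $g_\tau=1$, Markov's inequality gives \eqref{e:FK}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:good}]
We write $u_t$ for $u_t(0)$ and $\nabla u_t$ for $\nabla u_t(0)$. Let $\cA$ be the sum over $w\in\Z^d$ of $\psi(w)$ times the number of jumps during $[0,\tau]$ across the $d$ bonds $\{w,w+e_i\}$. Let
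\[
I=\int_0^\tau\sum_w\psi(w)\chi_w(\eta_t)\,dt .
\]

\medskip\noindent\textbf{Step 1.} We average \eqref{e:FK} over the level sets of $\psi$. Let $\delta=e^{-\sqrt\ell}$. For $\delta\le\lambda<\max\psi$, let $S_\lambda=\{\psi>\lambda\}$ and let $V_\lambda$ be its $(R+1)$-neighbourhood. By \eqref{e:psi}, $S_\lambda\subset B(0,\ell^{3/2})$, and there are at most $\ell^{2d}$ distinct such sets. Also,
\begin{equation}\label{e:tail}
\sum_w\min(\psi(w),\delta)\le\sum_w\sqrt{\psi(w)\delta}\le C\ell^{d/2}e^{-\sqrt\ell/2}.
\end{equation}
For large $\ell$, the following hold together with probability at least $1-\ell^{-6}$:
\begin{equation}\label{e:event}
\text{\eqref{e:FK} holds for every }S_\lambda,\qquad\cA\le2\Lambda I+R,\qquad\sum_w\min(\psi(w),\delta)\bar J_\tau(w)\le1 .
\end{equation}
The first part follows from a union bound, and the third from \eqref{e:tail} and Markov's inequality. For the second, view $\cA$ and $I$ as functions of the final time. Then $\cA$ has jumps of size at most one and grows at mean rate at most $\Lambda\,dI/dt$. So $\exp(\cA-2\Lambda I)$ is a supermartingale. From now on we work on the event \eqref{e:event}.

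Let $\psi^+(w)$ be the maximum of $\psi$ on $B(w,R+1)$, so that $V_\lambda=\{\psi^+>\lambda\}$. By \eqref{e:psi}, the values of $\psi^+$ at the two endpoints of a bond at $w$ are both $(1+O(R/\ell))\psi(w)$, and they differ by at most $C\psi(w)/\ell$. The bond is contained in $V_\lambda$ when $\lambda$ is below both values, and it has exactly one endpoint in $V_\lambda$ when $\lambda$ lies between them. Integrating over $\lambda\in[\delta,\max\psi)$, we find
\[
\int J^{V_\lambda}_\tau d\lambda\le\av{J_\tau}(0)+\frac{CR}\ell\cA+1,\qquad
\int N^{V_\lambda}_\tau d\lambda\le\frac C\ell\cA,\qquad
\int(|V_\lambda|+R)\,d\lambda\le C .
\]
Moreover $\int\one\{w\in S_\lambda\}\,d\lambda=\psi(w)-\min(\psi(w),\delta)$. Put $\kappa=\gamma/\theta$. Using \eqref{e:tail} and $\theta\ge c$, the integral of \eqref{e:FK} gives
\begin{equation}\label{e:averaged}
\av{J_\tau}(0)\ \ge\ \kappa I-\kappa\Gamma\int_0^\tau\sum_w\psi(w)G_w(\eta_t)\,dt-\frac{CR}\ell\cA-C .
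\end{equation}

\medskip\noindent\textbf{Step 2.} We express the right-hand side through the initial profile. A jump across a bond at $w$ changes $u_t$ by at most $C\psi(w)/\ell$, and it changes $\nabla u_t$ by at most $C\psi(w)/\ell^2$. Hence, for $t\le\tau$,
\begin{equation}\label{e:slow}
|u_t-u_0|\le C\cA/\ell,\qquad|\nabla u_t-\nabla u_0|\le C\cA/\ell^2 .
\end{equation}
We also have $\sum_w\psi(w)G_w(\eta_t)=(2d-1)\nabla u_t+O(\ell^{-2})$. Therefore
\begin{equation}\label{e:grad}
\int_0^\tau\sum_w\psi(w)G_w(\eta_t)\,dt\le(2d-1)\,\tau\,(\nabla u_0)_++C\ell^{-1/2}(1+\cA).
\end{equation}

Next, every configuration satisfies the isoperimetric inequality
\begin{equation}\label{e:cheeger}
u_t(1-u_t)\le C\ell\sum_w\psi(w)\chi_w(\eta_t).
\end{equation}
To see this, let $W$ and $W'$ be independent with law $\psi$, so that $2u_t(1-u_t)$ is the mean of $|\eta_t(W)-\eta_t(W')|$. Join $W$ to $W'$ by changing one coordinate at a time. Let $\phi$ be the one-dimensional marginal of $\psi$. For every $k$, one of the two half-lines separated by the bond $\{k,k+1\}$ has $\phi$-mass at most $C\ell\phi(k)$. Hence the path uses the bond $\{w,w+e_i\}$ with probability at most $C\ell\psi(w)$, and \eqref{e:cheeger} follows.

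Combining \eqref{e:cheeger} with \eqref{e:slow}, we obtain
\begin{equation}\label{e:Ilower}
I\ge c\sqrt\ell\,u_0(1-u_0)-C\ell^{-1/2}\cA .
\end{equation}

\medskip\noindent\textbf{Step 3.} Note that $c(\log\ell)^{-2d-3}\le\kappa\le CR^{-d-1}$. Since $\av{\bar J_\tau}(0)\le\cA$, the estimates \eqref{e:averaged} and \eqref{e:grad} give, for large $\ell$,
\[
F(0)\ge\kappa I-\tau(\nabla u_0)_+-2\ell^{-1/5}\cA-C .
\]
We split $\kappa I$ into two halves. By \eqref{e:event} and \eqref{e:Ilower} respectively,
\[
\frac{\kappa I}2\ge3\ell^{-1/5}\cA-1,\qquad
\frac{\kappa I}2\ge\ell^{2/5}u_0(1-u_0)-\ell^{-1/5}\cA .
\]
The terms in $\cA$ cancel, and we are left with $F(0)\ge\ell^{2/5}u_0(1-u_0)-\tau(\nabla u_0)_+-C$. This implies \eqref{e:local}.
\end{proof}

\subsection{Dilution and backbends}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Choose $\alpha\in(0,1]$ such that $p:=\PP(a_0\ge\alpha)>0$ for the unmodified law. Suppose that each bond is modified with probability $\varepsilon\in[0,1)$. The conditions \eqref{e:h1} and \eqref{e:h2} hold if no bond of $B(0,\ell^2)$ is modified and the unmodified rates satisfy \eqref{e:h2}. By Proposition~\ref{p:good}, for large $\ell$ and $N>10\ell^2$,
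\[
\PP(\text{the origin is bad})\le(3\ell^2)^d\big((1-p)^R+\varepsilon\big).
\]
As $R\ge(\log\ell)^2$, the term $(1-p)^R$ decays faster than any power of $\ell$. Fix $\ell\ge c_0(\rho(1-\rho))^{-15}$ so large that Proposition~\ref{p:good} applies and $(3\ell^2)^d(1-p)^R\le\frac12\ell^{-16d}$. Then put $\varepsilon_0=\frac12\,3^{-d}\ell^{-18d}$. The criterion \eqref{e:criterion} holds for every $\varepsilon\le\varepsilon_0$, including $\varepsilon=0$. Theorem~\ref{t:criterion} now gives \eqref{e:main} with $c=1/(2\ell^{3/2})$.
\end{proof}

\begin{remark}
For the unmodified law, $\ell$ can be chosen of order $(\rho(1-\rho))^{-15}$. So \eqref{e:main} holds with $c=c'(\rho(1-\rho))^{23}$, where $c'>0$ does not depend on $\rho$. We have made no effort to optimize this exponent.
\end{remark}

\section{Conclusion and open problems}\label{s:conclusion}

We have shown that in dimension $d\ge2$ a driven exclusion process conducts for every law of bounded random conductances on the driven bonds that is not concentrated at zero. The conclusion is stable under a small density of arbitrary defects on these bonds. The proof needs no information on the stationary measure, and it reduces the problem to an estimate in a single finite box.

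The main remaining question concerns disorder on the transverse bonds, and in particular the isotropic percolation cluster of \cite{RB}. The identity \eqref{e:slope} then acquires an additional transverse current. Its mean vanishes by symmetry, but we cannot control its fluctuations on large scales. A bound on its size alone should not be enough, because weak transverse drifts of opposite signs in wide strips could sort the particles into full and empty channels.

Two further questions arise within our model. First, suppose that each longitudinal bond points against the field with probability $\varepsilon$. One expects a positive current for all $\varepsilon<1/2$, while our result needs $\varepsilon$ to be small. Second, we have excluded complete phase separation, but not the coexistence of two intermediate densities. It would be interesting to know whether the flux can have a flat piece in dimension $d\ge2$, as it does in dimension one \cite{TB,BB}.

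\end{document}
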